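# Poly-loglog Approximation for Distance-Constrained Vehicle Routing

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Distance-Constrained Vehicle Routing Problem, clients must be visited by as few tours as possible, each starting at a depot and having length at most $D$. We approximate this problem within a factor $O((\log\log D)^2)$, for symmetric as well as asymmetric distances. The best previous ratio in terms of $D$ was $O(\log D/\log\log D)$, obtained by Friggstad and Swamy for symmetric distances. Our guarantee is relative to the configuration LP. We also show that the integrality gap of this LP is $\Omega(\log\log D)$, so the gap is $(\log\log D)^{\Theta(1)}$. The algorithm rounds a circulation in a split graph, which resembles one used by Svensson, Tarnawski and Végh for ATSP with two edge weights.

## 1 Introduction

Vehicles leave a depot, visit clients, and must be back before the working day ends. How many vehicles are needed? This is the Distance-Constrained Vehicle Routing Problem (DVRP), one of the basic models of vehicle routing, studied since at least the 1980s [LDN84, LSD92]. We write $n$ for the number of clients, $D$ for the bound on the length of a tour, and $\mathrm{OPT}$ for the minimum number of tours. Distances are integers and satisfy the triangle inequality.

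For symmetric distances, Nagarajan and Ravi [NR12] gave an $O(\log\min\{n,D\})$-approximation. They also showed that $O(\log(1/\varepsilon))\cdot\mathrm{OPT}$ tours can be found if tours of length $(1+\varepsilon)D$ are allowed. Friggstad and Swamy [FS14] obtained the ratio $O(\min\{\mathrm{OPT},\log D/\log\log D\})$, which to our knowledge has not been improved since. They bounded the integrality gap of the natural configuration LP by the same quantity, and raised the possibility that the structure of DVRP allows better guarantees. For asymmetric distances, greedy set cover combined with directed orienteering [NR11, STV20] gives $O(\log^2 n)$.

Constant ratios are known in special cases. On trees there is a $2$-approximation [NR12], and a ratio of about $1.691$ can be reached in time polynomial in $n$ and $D$ [DMZ23]. Another case is *regret-bounded* routing, where all clients tolerate the same detour. It has a constant-factor approximation for symmetric distances [FS14] and, by recent work of Christalla and Traub [CT26], for asymmetric ones.

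In DVRP the tolerable detour depends on the client and ranges over about $\log D$ scales. The earlier analyses pay a constant for each scale, or nearly so. We pay only the squared logarithm of the number of scales.

**Theorem 1.1.** *DVRP, with symmetric or asymmetric distances, has a deterministic polynomial-time approximation algorithm with ratio*
$$O\big(\log^2(2+\min\{\mathrm{OPT},\ \log D\})\big).$$
*The ratio holds with respect to the configuration LP.*

This improves both bounds of [FS14] exponentially. On unweighted graphs we may assume $D\le (n+1)^2$, and the ratio becomes $O((\log\log n)^2)$. With tours of length $(1+\varepsilon)D$ it becomes $O(\log^2(2+\log(1/\varepsilon)))$, as we show in Section 3. Our second result shows that the configuration LP does not allow much more.

**Theorem 1.2.** *For every integer $M\ge2$ there is a symmetric DVRP instance with $\log n=\Theta(M)$ and $\log\log D=\Theta(M)$ on which the integrality gap of the configuration LP is at least $M/256-1/4$.*

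The gap of any set cover LP is $O(\log n)$ [Lov75]. So the worst-case gap for DVRP is $\Theta(\log n)$ in terms of $n$. In terms of the other two parameters it is $(\log\log D)^{\Theta(1)}$ and $(\log \mathrm{OPT})^{\Theta(1)}$.

Our algorithm has parallels with the work of Svensson, Tarnawski and Végh [STV18] on the Asymmetric Traveling Salesman Problem (ATSP) with two edge weights. There, an expensive edge creates a *debt*. Every vertex is split into two copies, one for flow that carries debt and one for flow that does not, so that rounding cannot mix the two. Small amounts of flow are bundled until rounding them up is affordable, and each vertex is served at its heavier copy. In our setting, the detour of a vehicle can be viewed as its debt. Debts now come in many sizes, and we use a different way of bundling (Theorem 2.1). Section 1.2 outlines the argument.

We do not determine the exponent of $\log\log D$ in the gap: our bounds place it between $1$ and $2$. Also, Theorem 1.2 concerns the relaxation and is not a hardness result.

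### 1.1 Notation and preliminaries

We are given a nonempty set $V$ of clients, a depot $r\notin V$, and nonnegative integer distances $d$ on $V\cup\{r\}$. They satisfy $d(v,v)=0$ and the triangle inequality, but need not be symmetric. A *route* is a sequence $P=(v_1,\dots,v_m)$ of distinct clients, with $m\ge1$. Its length is
$$\mathrm{len}(P)=d(r,v_1)+\sum_{i<m}d(v_i,v_{i+1})+d(v_m,r).$$
The route is *feasible* if $\mathrm{len}(P)\le D$.

> **DVRP**
>
> *Given:* Clients $V$, a depot $r$, distances $d$, and a positive integer $D$.
>
> *Find:* A minimum number of feasible routes that together contain all clients.

The analysis of our algorithm never uses the triangle inequality with $r$ as the middle point. Setting $d(v,r)=0$ therefore covers the variant in which vehicles need not return.

**Configuration LP.** The relaxation has a variable for every feasible route:
$$\mathrm{LP}=\min\Big\{\sum_P z_P\ :\ \sum_{P\ni v}z_P\ge1\ \text{ for all }v\in V,\ \ z\ge0\Big\}.$$
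Clearly $1\le\mathrm{LP}\le\mathrm{OPT}$. Our algorithm does not need to solve this LP.

**Slack and regret.** The *slack* of a client is $\sigma(v)=D-d(r,v)-d(v,r)$. We assume $\sigma\ge0$, since otherwise there is no solution. Detours are measured by the regret distance of [FS14] and its mirror image:
$$\rho^+(u,v)=d(r,u)+d(u,v)-d(r,v),\qquad \rho^-(u,v)=d(u,v)+d(v,r)-d(u,r).$$
Both are nonnegative and integral, and both satisfy the triangle inequality on $V$. For a sequence of clients, $\rho^\pm$ denotes the sum over consecutive pairs. The terms involving $r$ telescope, which gives the following identity.

**Fact 1.3.** *For every sequence $P=(v_1,\dots,v_m)$ of clients and every $i$,*
$$\mathrm{len}(P)=D-\sigma(v_i)+\rho^+(v_1,\dots,v_i)+\rho^-(v_i,\dots,v_m).$$

**Rounding circulations.** In a digraph, $\delta^-(S)$ is the set of edges entering a vertex set $S$. A *circulation* is a nonnegative edge vector $x$ with equal inflow and outflow at every vertex. For edge weights $w$ we write $w(x)=\sum_e w(e)x_e$. Given a distinguished vertex $s$, the *connectivity* of a vertex $p\ne s$ is
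$$\lambda_x(p)=\min\{x(\delta^-(S)) : p\in S,\ s\notin S\}.$$
This is the maximum $s$-$p$ flow under capacities $x$. Note that $\lambda_{x+x'}\ge\lambda_x+\lambda_{x'}$.

We use two known theorems. The first grew out of [Sve15, STV18] and was proved in [STV20].

**Theorem 1.4** ([STV20, TV22]). *There are a constant $\alpha$ and a polynomial-time algorithm with the following property. Given a strongly connected digraph with weights $w\ge0$, it finds a closed walk through all vertices. The weight of this walk is at most $\alpha\,w(x)$ for every circulation $x$ that has $x(\delta^-(S))\ge1$ for all nonempty proper vertex subsets $S$.*

One can take $\alpha=23$ by [TV22], or $\alpha=15$ by [Vyg26].

**Theorem 1.5** ([Fra89, Jac88]). *Let $(z,v)$ be an edge of a loopless Eulerian directed multigraph. Then there is an edge $(u,z)$ such that replacing these two edges by $(u,v)$ preserves the maximum number of edge-disjoint paths between any two vertices other than $z$.*

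They combine in a standard way.

**Lemma 1.6.** *Consider a strongly connected digraph with weights $w\ge0$, a vertex $s$, and a nonempty vertex set $T$ not containing $s$. Let $x$ be a rational circulation with $\lambda_x(p)\ge1$ for all $p\in T$. Then a closed walk through $T\cup\{s\}$ of weight at most $\alpha\,w(x)$ can be found in polynomial time.*

*Proof.* Apply Theorem 1.4 to the complete digraph on $T\cup\{s\}$ with shortest-path weights. Then expand the edges of the resulting walk into shortest paths.

To bound the weight, scale $x$ to an Eulerian multigraph. Use Theorem 1.5 to isolate the vertices outside $T\cup\{s\}$ one by one, discarding loops. This does not increase the total shortest-path weight. After scaling back, we have a circulation on $T\cup\{s\}$ of weight at most $w(x)$ in which every nonempty subset of $T$ has inflow at least $1$. A proper subset containing $s$ has the same inflow as its complement, so Theorem 1.4 applies to this circulation. ∎

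### 1.2 Technical overview

**Two slack values.** Suppose that each client has either a very small or a very large slack. The routes of an LP solution add up to a circulation, and Lemma 1.6 rounds it with a constant loss in total regret. However, the rounding may spread the large detours over all vehicles. A vehicle that has made such a detour can no longer serve a client of small slack.

The split graph prevents this. Give each client two copies, one in a layer for routes with small regret and one in a layer for routes with large regret. A client of small slack may be served only in the first layer. Every client has a permitted copy with connectivity at least $1/2$. We choose that copy, double the circulation, round it, and cut the resulting walk into routes.

**Many slack values.** With $\Lambda$ scales of slack we use $\Lambda$ layers, ordered by the debt they allow. Each client may be served in a prefix of the layers. Its best copy may now have connectivity only $1/\Lambda$.

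Flow can always be moved to a layer that allows more debt, but it then becomes useless for clients of smaller slack. Copying every layer into all later layers would collect the whole connectivity of each client in one copy, but it could multiply the weight by $\Lambda$. Either way we lose a factor $\Lambda$.

We instead bundle the layers along dyadic intervals. Each layer is then copied $O(\log\Lambda)$ times, and each prefix is a union of $O(\log\Lambda)$ bundles. These two factors give the ratio $O(\log^2\Lambda)$. If we first merge consecutive layers that carry little flow, then $\Lambda$ can be replaced by $O(\mathrm{LP})$.

**The lower bound.** A detour restricts how far from the depot a vehicle can still go, so it acts as a debt with a due date. We first show that arbitrary due dates can be realized in a symmetric metric.

We then build an instance in which every client sees $M$ classes of vehicles. Each class is twice as large as the previous one and is more restricted. Fractionally, each class covers a $1/M$ fraction of every client. Integrally, the work of a class is of no use unless that class is $\Omega(M)$ times larger. The reason is that the instance regroups the clients between classes, so that those already covered are mixed with those that are not.

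## 2 The Bundling Theorem

This section isolates the combinatorial statement behind the bundling. In the application, $m_t$ is the weight of the LP solution at debt level $t$, and $y_t$ is the connectivity of one client at that level. For a set $I$ of indices we write $y(I)=\sum_{t\in I}y_t$.

**Theorem 2.1.** *Let $m_1,\dots,m_\Lambda\ge0$ have sum $m$, and let $h=1+\lfloor\log_2\min\{\Lambda,\,4m+1\}\rfloor$. In polynomial time one can find a family $\mathcal I$ of intervals of $\{1,\dots,\Lambda\}$ with the following properties.*

1. *Every index lies in at most $h$ intervals of $\mathcal I$.*
2. *If $0\le y_t\le m_t$ for all $t$ and $y_1+\dots+y_\ell\ge1$, then some $I\in\mathcal I$ satisfies $I\subseteq\{1,\dots,\ell\}$ and $y(I)\ge 1/(2h)$.*

The intervals below are those of the binary counter used in data structures [BS80, Fen94]. Dyadic intervals also appear in the approximation algorithms of Bosman and Olver for inventory routing [BO20].

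*Proof.* We partition the indices into consecutive *blocks*. A block starts with the first unassigned index, and absorbs the following indices for as long as its total $m$-value stays at most $1/2$. Let $B$ be the number of blocks.

A block with more than one index has $m$-value at most $1/2$. Any two consecutive blocks together have $m$-value more than $1/2$. Hence $\lfloor B/2\rfloor\le 2m$, and so $B\le\min\{\Lambda,4m+1\}$.

For $1\le b\le B$, let $2^j$ be the largest power of two dividing $b$. Let $I_b$ be the union of the blocks $b-2^j+1,\dots,b$, and put $\mathcal I=\{I_1,\dots,I_B\}$. Intervals with the same $j$ are disjoint, and $0\le j\le h-1$. This proves the first property.

For the second, let blocks $1,\dots,b$ be those contained in $\{1,\dots,\ell\}$. The remaining indices up to $\ell$, if there are any, form a proper part of block $b+1$. That block then has more than one index, so these indices have $y$-value at most $1/2$. Thus blocks $1,\dots,b$ have $y$-value at least $1/2$.

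Removing $I_b$ from these blocks leaves blocks $1,\dots,b'$, where $b'$ is $b$ with its lowest nonzero binary digit cleared. Repeating this partitions blocks $1,\dots,b$ into at most $h$ members of $\mathcal I$. One of them has $y$-value at least $1/(2h)$. ∎

## 3 Algorithm for DVRP

For each client $v$, round $\sigma(v)+\frac12$ down to a number of the form $2^j$ with integer $j\ge-1$. Let $R_1<\dots<R_\Lambda$ be the distinct values obtained. The *level* $\ell(v)$ is the index of the value of $v$, so that
$$R_{\ell(v)}\le\sigma(v)+\tfrac12<2R_{\ell(v)}.\tag{1}$$
We have $\Lambda\le\min\{n,\ 1+\log_2(2D+1)\}$. Theorem 1.1 therefore follows from the next statement.

**Theorem 3.1.** *There is a polynomial-time algorithm that covers all clients by at most*
$$16\alpha\,\big(1+\log_2\min\{\Lambda,\ 17\,\mathrm{LP}\}\big)^2\cdot\mathrm{LP}$$
*feasible routes.*

The bicriteria bound from the introduction follows as well. For $0<\varepsilon\le1$, run the algorithm with the bound $D+\lfloor\varepsilon D\rfloor$. This does not increase $\mathrm{LP}$. All values $\sigma(v)+\frac12$ now lie between $\varepsilon D/2$ and $3D$, so $\Lambda\le2+\log_2(6/\varepsilon)$.

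In Section 3.1 we construct the split graph and a circulation on it. In Section 3.2 we turn this circulation into routes.

### 3.1 Constructing the split graph and the circulation

**Definition 3.2.** The *split graph* $G_{\rm sp}$ has a vertex $s$ and one *layer* for each pair $(a,t)$ with $a\in\{+,-\}$ and $1\le t\le\Lambda$. Layer $(a,t)$ contains a copy $v^{a,t}$ of every client $v$. The edges and their weights $w$ are:

- $(u^{a,t},v^{a,t})$ of weight $\rho^a(u,v)/R_t$, for all $u\neq v$;
- $(s,v^{a,t})$ of weight $1$;
- $(v^{a,t},s)$ of weight $0$.

A copy $v^{a,t}$ is *admissible* if $t\le\ell(v)$.

A vehicle that enters layer $(a,t)$ may run up a debt of $R_t$. One unit of weight corresponds either to a new vehicle or to a full debt. The two signs represent the outward and the homeward part of a route. Note that $G_{\rm sp}$ is strongly connected and that different layers are linked only through $s$.

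**Finding a fractional circulation.** Let $x^\star$ be a circulation of minimum weight in $G_{\rm sp}$ subject to
$$\sum_{p\text{ admissible copy of }v}\lambda_{x}(p)\ge1\qquad\text{for all }v\in V.\tag{2}$$
To write this as a linear program, replace $\lambda_x(p)$ by a variable that is bounded above by $x(\delta^-(S))$ for all $S$ with $p\in S$ and $s\notin S$. These constraints can be separated by minimum cut computations. So a rational optimum $x^\star$ can be found in polynomial time.

**Lemma 3.3.** $w(x^\star)\le4\,\mathrm{LP}$.

*Proof.* Consider a feasible route $P=(v_1,\dots,v_m)$. Let $v_i$ be a client of minimum slack on $P$, and let $t=\ell(v_i)$. Map $P$ to the two cycles
$$s,\ v_1^{+,t},\dots,v_i^{+,t},\ s\qquad\text{and}\qquad s,\ v_i^{-,t},\dots,v_m^{-,t},\ s.$$
All clients of $P$ have level at least $t$, so each has an admissible copy on one of the cycles. By Fact 1.3, the two regrets sum to at most $\sigma(v_i)$. By (1), the two cycles have total weight at most $2+\sigma(v_i)/R_t\le4$.

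Add up these cycles with the coefficients $z_P$ of an optimal solution of the configuration LP. A cycle through $s$ with coefficient $z_P$ contributes $z_P$ to the connectivity of each copy on it. Hence the sum satisfies (2), and its weight is at most $4\,\mathrm{LP}$. ∎

**Bundling the layers.** Let $x^{a,t}$ be the restriction of $x^\star$ to the edges with an endpoint in layer $(a,t)$. It is a circulation. A simple path from $s$ stays in one layer, so $x^{a,t}$ gives the copies in its layer the same connectivity as $x^\star$ does.

Apply Theorem 2.1 to the numbers
$$m_t=w(x^{+,t})+w(x^{-,t}).$$
Their sum is $w(x^\star)\le4\,\mathrm{LP}$. We obtain a family $\mathcal I$ and a number $h\le1+\log_2\min\{\Lambda,17\,\mathrm{LP}\}$.

Let $I\in\mathcal I$ have largest element $\tau$. For each $t\in I$ and each sign $a$, move $x^{a,t}$ to the corresponding edges of layer $(a,\tau)$. Let $x^I$ be the sum of the moved circulations, and define
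$$x_{\rm sp}=4h\sum_{I\in\mathcal I}x^I .$$

**Lemma 3.4.** *We have $w(x_{\rm sp})\le16h^2\,\mathrm{LP}$. Moreover, every client has an admissible copy $p$ with $\lambda_{x_{\rm sp}}(p)\ge1$.*

*Proof.* Moving flow to a higher level does not increase its weight, because the $R_t$ are increasing. So $w(x^I)\le\sum_{t\in I}m_t$. Every level lies in at most $h$ intervals, and hence
$$w(x_{\rm sp})\le4h\cdot h\cdot w(x^\star)\le16h^2\,\mathrm{LP}.$$

Now fix a client $v$, and let $y_t=\lambda_{x^\star}(v^{+,t})+\lambda_{x^\star}(v^{-,t})$. The connectivity of a copy is at most the flow from $s$ into its layer, and that flow has weight $1$ per unit. Thus $y_t\le m_t$. By (2), $y_1+\dots+y_{\ell(v)}\ge1$.

Theorem 2.1 gives an interval $I\in\mathcal I$ with largest element $\tau\le\ell(v)$ and $y(I)\ge1/(2h)$. Since connectivity is superadditive,
$$\lambda_{x^I}(v^{+,\tau})+\lambda_{x^I}(v^{-,\tau})\ge y(I)\ge\frac1{2h}.$$
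Both copies are admissible, and one of them has connectivity at least $1/(4h)$ in $x^I$. ∎

### 3.2 Obtaining the routes

For each client, choose an admissible copy of maximum connectivity in $x_{\rm sp}$. Call the chosen copies *terminals*. By Lemmas 3.4 and 1.6, we can find a closed walk $W$ through $s$ and all terminals with
$$w(W)\le16\alpha h^2\,\mathrm{LP}.\tag{3}$$

Cut $W$ at every visit to $s$. This yields *excursions* from $s$, each of which stays in one layer. In each excursion, keep only the sequence of terminals that it visits.

Scan each such sequence from left to right and divide it into *pieces*. The next terminal joins the current piece if the total weight of the edges inside the piece stays at most $1$. Otherwise it starts a new piece. Finally, replace the copies in each piece by their clients and skip repeated visits. The resulting routes are the output.

The table lists the objects computed along the way.

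| object | graph | integral | obtained by |
|---|---|---|---|
| $x^\star$ | $G_{\rm sp}$ | no | minimizing weight subject to (2) |
| $x_{\rm sp}$ | $G_{\rm sp}$ | no | bundling and scaling |
| $W$ | $G_{\rm sp}$ | yes | rounding (Lemma 1.6) |
| routes | original instance | yes | cutting $W$ into pieces |

Every step takes polynomial time. Every client is covered, because its terminal lies on $W$. Together with (3), the next two lemmas prove Theorem 3.1.

**Lemma 3.5.** *The algorithm returns at most $w(W)$ routes.*

**Lemma 3.6.** *Every returned route is feasible.*

#### 3.2.1 Counting the routes – proof of Lemma 3.5

Consider an excursion of weight $1+c$, where the $1$ is for the edge leaving $s$. Weights inside a layer are nonnegative and satisfy the triangle inequality. So the sequence of terminals of this excursion has weight at most $c$.

Take any piece other than the last, together with the edge to the next piece. These edges have total weight more than $1$, and different pieces use disjoint parts of the sequence. Hence the excursion gives at most $1+c$ pieces. Summing over all excursions proves the lemma. ∎

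#### 3.2.2 Respecting the distance bound – proof of Lemma 3.6

Consider a piece in layer $(a,t)$, with client sequence $(v_1,\dots,v_m)$. Its weight is at most $1$, so $\rho^a(v_1,\dots,v_m)\le R_t$. All its copies are admissible, so (1) gives $R_t\le\sigma(v_i)+\frac12$ for every $i$. Regrets and slacks are integers, and therefore
$$\rho^a(v_1,\dots,v_m)\le\sigma(v_i)\qquad\text{for every } i.$$
Apply Fact 1.3, with $i=m$ if $a=+$ and with $i=1$ if $a=-$. It shows that the sequence has length at most $D$. Skipping repeated visits does not increase the length. ∎

## 4 The Integrality Gap

In this section we prove Theorem 1.2. We first reduce it to a statement about paths in an acyclic digraph, and then construct the digraph.

### 4.1 Debts with due dates

Consider a digraph on the clients $1,\dots,n$ in which every arc $(p,p')$ has $p<p'$ and carries a *due date* $\mathrm{due}(p,p')\in\{p',\dots,n\}$. A path is *timely* if its last client is at most the due date of each of its arcs. A single client is a timely path.

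**Lemma 4.1.** *There is a symmetric DVRP instance on these clients, with $D=6(3n)^n$, such that:*

1. *every timely path is a feasible route;*
2. *the clients of every feasible route can be covered by two timely paths.*

*Proof.* Let $a_p=(3n)^{n+1-p}$, so that $D=6a_1$. Define heights $\eta(r)=0$ and $\eta(p)=3a_1-a_p$. Form an undirected graph with the following edges:

- an edge $\{r,p\}$ of length $\eta(p)$, for every client $p$;
- an edge $\{p,p'\}$ of length $\eta(p')-\eta(p)+a_{\mathrm{due}(p,p')}/n$, for every arc $(p,p')$.

All lengths are positive integers. Let $d$ be the shortest-path metric of this graph.

A timely path ending at $p$ has fewer than $n$ arcs, and each has $a_{\rm due}\le a_p$. As a route, its length is therefore at most $2\eta(p)+a_p\le D$. This proves the first claim.

For the second, expand a feasible route into a closed walk in the graph, and let $q$ be the largest client on this walk. Cut the walk at one visit to $q$ and reverse the second part. This gives two walks from $r$ to $q$.

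Define the *excess* of a step from $u$ to $v$ as its length minus $\eta(v)-\eta(u)$. Excesses are nonnegative. Over both walks they sum to at most $D-2\eta(q)=2a_q$. This rules out three kinds of steps:

- A step from a client $p$ to $r$ has excess $2\eta(p)\ge4a_1\ge4a_q$.
- A step from $p'$ to a smaller client $p$ has excess at least $2(a_p-a_{p'})\ge4a_{p'}\ge4a_q$.
- A step along an arc with due date less than $q$ has excess $a_{\rm due}/n\ge3a_q$.

Hence each of the two walks consists of $r$ followed by a timely path. ∎

### 4.2 Constructing the instance

The regrouping mentioned in the overview uses the following form of expansion.

**Lemma 4.2.** *For every even $N\ge2$ there is a list of $64$ perfect matchings on $N$ points with the following property. For every set $S$ of at most $N/16$ points, one of the matchings has at most $N/64$ pairs inside $S$.*

*Proof.* Fix $S$, and let $k=\lfloor N/64\rfloor+1$. Order the points uniformly at random and pair consecutive points. The probability that at least $k$ pairs lie inside $S$ is at most
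$$\binom{N/2}{k}16^{-2k}\le\Big(\frac{32e}{256}\Big)^k<2^{-N/64}.$$
So $64$ independent matchings all fail for $S$ with probability less than $2^{-N}$. A union bound over the sets $S$ finishes the proof. ∎

**A tree of partitions.** Fix $M\ge2$ and a set $\Omega$ of $M2^{M-1}$ *tokens*. Take the complete ordered $64$-ary tree of height $M-1$, whose leaves have height $0$. We give each node $\beta$ of height $i$ a partition $\Pi_\beta$ of $\Omega$ into $M2^i$ parts.

At the root, the parts are the singletons. For an inner node $\beta$, apply Lemma 4.2 with the parts of $\Pi_\beta$ as points. The partition of the $c$-th child of $\beta$ is obtained by merging the pairs of the $c$-th matching.

The use of layers with geometrically growing budgets is in the spirit of the gap instances for fire containment [CC10].

**Clients and arcs.** Let $L=2^M-1$. The clients are the triples $(j,f,\omega)$, where $j\in\{1,\dots,L\}$ is the *stage*, $f$ is a leaf, and $\omega$ is a token. We number them lexicographically, with the leaves ordered from left to right. There are $n=LM\cdot128^{M-1}$ clients. Thus $\log n=\Theta(M)$, and the bound $D$ of Lemma 4.1 has $\log\log D=\Theta(M)$.

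For $0\le i\le M-1$, call two clients $(j,f,\omega)$ and $(j,f',\omega')$ of the same stage *$i$-compatible* if one of the following holds:

- $f$ and $f'$ have different ancestors at height $i$;
- they have the same ancestor $\beta$ at height $i$, and $\omega$ and $\omega'$ lie in the same part of $\Pi_\beta$.

Here a node counts as its own ancestor. Partitions become coarser down the tree, so for $i\ge1$, $i$-compatible clients are also $(i-1)$-compatible.

There are two kinds of arcs.

- Each client has an arc, with due date $n$, to every client of a later stage.
- Within stage $j$, each client has an arc to every later client that is $0$-compatible with it. Let $\kappa$ be the largest $i$ for which the two are $i$-compatible. The due date of the arc is the last client of stage $\min\{L,\ j+2^{\kappa+1}-2\}$.

This completes the construction. It has the following two properties.

**Lemma 4.3.** *The clients can be covered fractionally by timely paths of total value less than $2L$.*

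**Lemma 4.4.** *Every cover of the clients by timely paths has more than $ML/64-1$ paths.*

By Lemma 4.1, the corresponding DVRP instance has $\mathrm{LP}<2L$ and $\mathrm{OPT}>ML/128-1/2$. Hence $\mathrm{OPT}/\mathrm{LP}\ge M/256-1/4$, which proves Theorem 1.2.

#### 4.2.1 A fractional cover – proof of Lemma 4.3

For each $k\in\{1,\dots,2L-1\}$ we define a random path $P_k$. Consider every stage $j$ with $1\le k-j+1\le L$, and let $i=\lfloor\log_2(k-j+1)\rfloor$. For each node $\beta$ of height $i$, pick a part of $\Pi_\beta$ uniformly at random. Include all clients $(j,f,\omega)$ with $f$ below $\beta$ and $\omega$ in that part. The path $P_k$ visits the included clients in increasing order.

Consecutive clients of $P_k$ in stage $j$ are $i$-compatible, so they are joined by an arc. Since $j+2^{i+1}-2\ge k$, the due date of this arc is no earlier than the end of stage $\min\{L,k\}$. The path has no client beyond that stage, so it is timely.

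Fix a client in stage $j$. For each $i\in\{0,\dots,M-1\}$ there are $2^i$ values of $k$ with $\lfloor\log_2(k-j+1)\rfloor=i$, and all of them are at most $j+L-1\le2L-1$. For each such $k$, the client lies on $P_k$ with probability $1/(M2^i)$. These probabilities sum to $1$. So the distributions of $P_1,\dots,P_{2L-1}$ add up to a fractional cover of value $2L-1$. ∎

#### 4.2.2 No small integral cover – proof of Lemma 4.4

Suppose that $N$ timely paths cover all clients and that $\mu=(N+1)/L$ is at most $M/64$. We first find a stage after which the paths do not end too quickly.

**Claim 1.** *There is a stage $j$ such that, for every $b\ge1$, at most $\mu b$ paths end in the stages $j,\dots,j+b-1$.*

*Proof.* Let $N_k$ be the number of paths ending in stage $k$. Choose $j\in\{1,\dots,L+1\}$ to maximize
$$F(j)=\mu(L+1-j)-\sum_{k\ge j}N_k .$$
Since $F(1)=1$ and $F(L+1)=0$, we have $j\le L$. For $j+b\le L+1$, the claim is the inequality $F(j)\ge F(j+b)$. It follows for larger $b$ because no path ends after stage $L$. ∎

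Fix this stage $j$. A path ending in stage $k\ge j$ has *class* $\lfloor\log_2(k-j+1)\rfloor$, which lies in $\{0,\dots,M-1\}$. Every path that visits stage $j$ has a class. By Claim 1, at most $\mu2^{i+1}\le M2^i/32$ paths have class $i$.

**Claim 2.** *Let $P$ be a path of class $i$, and let $\beta$ be a node of height $i$. The tokens of all clients $(j,f,\omega)$ on $P$ with $f$ below $\beta$ lie in a single part of $\Pi_\beta$.*

*Proof.* The path ends in a stage $k\ge j+2^i-1$. It is timely, so each of its arcs within stage $j$ has $j+2^{\kappa+1}-2\ge k$. This forces $\kappa\ge i$. Thus consecutive clients of $P$ in stage $j$ are $i$-compatible.

The clients of stage $j$ below $\beta$ form an interval of the numbering, so those on $P$ are consecutive on $P$. The claim now follows from the definition of $i$-compatibility. ∎

For each node $\beta$ of height $i$ and each path of class $i$ that visits such a client, *mark* the part given by Claim 2. At most a $1/32$ fraction of the parts of each $\Pi_\beta$ is marked.

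Call a part of $\Pi_\beta$ *done* if each of its tokens lies in a marked part at some ancestor of $\beta$. Every client $(j,f,\omega)$ is on a path of some class $i$, so $\omega$ lies in a marked part at the height-$i$ ancestor of $f$. Hence at every leaf all parts are done. The next claim contradicts this.

**Claim 3.** *At every height there is a node $\beta$ at which at most a $1/16$ fraction of the parts is done.*

*Proof.* At the root, the done parts are exactly the marked ones, so the claim holds there.

Suppose it holds at an inner node $\beta$. A part at a child of $\beta$ is the union of two parts of $\Pi_\beta$. It is done only if it is marked or both of these parts are done. By Lemma 4.2, there is a child at which at most $|\Pi_\beta|/64$ parts are unions of two done parts. This is a $1/32$ fraction of the parts of that child. The marked parts add at most another $1/32$. ∎

Therefore $\mu>M/64$, that is, $N>ML/64-1$. This completes the proof of Lemma 4.4. ∎
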